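\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremlocal}{Theorem 4.3}
\newtheorem*{theoremglobal}{Theorem 6.3}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\hb}{\hbar}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\tV}{\widetilde V}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Spectral Determination of Generic Potentials]{Semiclassical Spectral Determination of Generic Potentials in All Dimensions}
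\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generic smooth confining potential of symbol type on $\RR^n$ is determined, up to a Euclidean motion, by the asymptotic expansion of the spectral measure of its semi-classical Schr\"odinger operator. The dimension is arbitrary, and neither symmetry nor analyticity is assumed. The main step is a local result: at a non-degenerate minimum, the quantum Birkhoff canonical form distinguishes a generic Taylor series from every other Taylor series, apart from its reflections.
\end{abstract}

\maketitle

\section{Introduction}

Consider on $\RR^n$ the operator
\begin{equation}
S_\hb=-\frac{\hb^2}{2}\Delta+V(x),
\end{equation}
where $V$ is smooth and real, and the set $\{V\le a\}$ is compact for some $a>\min V$. The spectrum of $S_\hb$ below $a$ is discrete, and for $f\in C_0^\infty((-\infty,a))$ there is an expansion
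\begin{equation}\label{tr}
(2\pi\hb)^n\trace f(S_\hb)\sim\sum_{k\ge0}\nu_k(f)\,\hb^{2k}.
\end{equation}
We say that $V$ and $\tV$ \emph{have the same invariants below $a$} if the sets $\{V\le a\}$ and $\{\tV\le a\}$ are compact and all the numbers $\nu_k(f)$ agree. This is the case if the two operators have the same eigenvalues below $a$ along a sequence $\hb\to0$, even up to a uniform error $O(\hb^\infty)$. If it holds for every $a$, we simply say that $V$ and $\tV$ \emph{have the same invariants}. Our question is whether $\tV$ must then be equal to $V\circ g$ for an isometry $g$ of $\RR^n$.

Guillemin and Wang \cite{GW} gave an algorithm for the $\nu_k$. From $\nu_0$ and $\nu_1$ they recovered a single well on the line under an asymmetry condition (a theorem of Colin de Verdi\`ere \cite{Col08}), and a radial well in the plane together with a radial magnetic field. Datchev, Hezari and Ventura \cite{DHV} showed that monotone radial wells are determined among potentials which need not be radial; for further even and radial results see \cite{FHS}. A second group of results recovers the Taylor series of $V$ at its minimum. This was done for $n=1$ in \cite{CoG}, for potentials even in every variable in \cite{GU}, and for potentials of the form $f(x_1^2,\dots,x_n^2)+x_n^3g(x_1^2,\dots,x_n^2)$ in \cite{Hez}. For $n=2$ and one reflection symmetry, K.~Wang \cite{Wan} recovers the series when certain coefficients are given. The closest result to ours is that of Wei \cite{Wei}, who shows that a generic series in two variables with one reflection symmetry is determined among series with that symmetry. To our knowledge, all previous determination results for $n\ge2$ impose a symmetry or a parity condition on $V$.

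We will show that generically no such condition is needed, in any dimension. For $d>0$ let $\cP^d$ be the set of smooth real functions satisfying
\begin{equation}\label{class}
|\partial^\alpha V(x)|\le C_\alpha(1+|x|)^{d-|\alpha|}\ \text{ for all }\alpha,
\qquad \liminf_{|x|\to\infty}|x|^{-d}V(x)>0 .
\end{equation}
With the best constants $C_\alpha$ as seminorms, $\cP^d$ is an open subset of a Fr\'echet space, and so it is a Baire space. Our main result is the following.

\begin{theoremglobal}
For every $n\ge1$ and $d>0$ there is a dense $G_\delta$ subset $\mathcal G$ of $\cP^d$ with the following property. If $V\in\mathcal G$, and $\tV\in\bigcup_{d'>0}\cP^{d'}$ has the same invariants as $V$, then $\tV=V\circ g$ for an isometry $g$ of $\RR^n$.
\end{theoremglobal}

Here $\tV$ is not required to be generic, and there is no restriction on the number of wells. The theorem is false with $\mathcal G=\cP^d$ (Remark \ref{counter}).

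The proof rests on a local theorem, which uses only energies near the bottom of the spectrum and needs no growth condition. At a non-degenerate minimum, in suitable Euclidean coordinates and after subtracting a constant, the Taylor series of $V$ is
\begin{equation}\label{taylor}
\frac12\sum_{j=1}^n\omega_j^2x_j^2+\sum_{b\ge3}V_b,
\qquad V_b=\sum_{|\alpha|=b}v_\alpha x^\alpha,\quad \omega_j>0 .
\end{equation}
Let $\Sigma=\{\pm1\}^n$ act by changing the signs of the coordinates. We say that \eqref{taylor} is \emph{in general position} if
\begin{enumerate}
\item[(a)] $\omega_1,\dots,\omega_n$ are algebraically independent over $\QQ$;
\item[(b)] $V_3\circ\sigma\ne V_3$ for every $\sigma\ne1$ in $\Sigma$;
\item[(c)] for some $m\ge3$, the $v_\alpha$ with $|\alpha|\ge m$ are algebraically independent over $\QQ(\omega)$.
\end{enumerate}
These conditions hold almost surely if the $\omega_j$ and the $v_\alpha$ are drawn independently from laws without atoms.

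\begin{theoremlocal}
Suppose that $V$ has a unique global minimum, which is non-degenerate, and that its Taylor series there is in general position. Let $\tV$ be any smooth potential with the same invariants as $V$ below some $a>\min V$. Then there is an isometry $g$ such that $\tV-V\circ g$ vanishes to infinite order at the minimum of $V\circ g$. If both potentials are real analytic, then $\tV=V\circ g$.
\end{theoremlocal}

In \S2 we pass from the $\nu_k$ to the quantum Birkhoff canonical form $B_V$. Earlier proofs go on to solve for $V_3,V_4,\dots$ from the first few powers of $\hb$ in $B_V$. We will instead use all powers of $\hb$, and study the linear relations satisfied by the \emph{first variation} of $B_V$. In \S3 we compute the leading terms of this variation. In \S4 we show that if $B_V=B_{\tV}$ and $V$ is in general position, then the two variations satisfy nearly the same relations, and that these relations determine the series. The principle that a generic point can be identified from the tangent space to the image of a map is borrowed from the study of tensor decompositions \cite{ChO} and of rigid frameworks \cite{Con}. In \S5 we show that the $L^2$ norms of the high derivatives of $V\in\cP^d$ are spectral invariants, and in \S6 we use this to pass from analytic potentials to smooth ones. One computation is left to an appendix.

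Since our theorems are generic and use every $\nu_k$, they do not contain the results on symmetric potentials quoted above. We do not treat magnetic fields.

\section{Trace Invariants and the Birkhoff Canonical Form}

We begin by recalling the construction of the canonical form (see \cite{ChV}). Put $\tau=-\hb^2/4$ and $\cA=\CC[[x,\xi,\tau]]$. We give $x_j$ and $\xi_j$ \emph{degree} $1$ and $\tau$ degree $4$. If $*$ is the Moyal product, the operator $\ad_G=\frac i\hb[G,\,\cdot\,]_*$ acts on $\cA$ by
\begin{equation}\label{ad}
\ad_Gg=\sum_{j\ge0}\tau^j\sum_{|\mu|+|\nu|=2j+1}
\frac{(-1)^{|\nu|}}{\mu!\,\nu!}\,
(\partial_\xi^\mu\partial_x^\nu G)(\partial_x^\mu\partial_\xi^\nu g).
\end{equation}
The term $j=0$ is the Poisson bracket $\{G,g\}$. Let $V$ be a formal series \eqref{taylor}, in which we allow the $v_\alpha$ to be complex, and set
\[
H=\frac{|\xi|^2}2+V,\qquad I_j=\frac{\xi_j^2+\omega_j^2x_j^2}2,\qquad H_2=\sum_jI_j .
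\]
The flows of the $I_j$ generate a linear symplectic action of a torus. Averaging over it gives a projection $g\mapsto\av g$ of $\cA$ onto $\CC[[I,\tau]]$, whose matrix in the basis of monomials has entries in $\QQ(\omega)$. The average $\av{x^\alpha}$ vanishes unless all $\alpha_j$ are even, and $\av{x^{2\alpha}}$ is a non-zero multiple of $I^\alpha$. Any two elements of $\CC[[I,\tau]]$ commute under $*$, because their bracket is both torus invariant and odd in $\xi$.

If the $\omega_j$ are linearly independent over $\QQ$, then $\{H_2,\cdot\}$ is invertible on series of average zero. We can then define $G_3,G_4,\dots$, with $G_b$ homogeneous of degree $b$, by
\begin{equation}\label{homol}
\{H_2,G_b\}=R_b-\av{R_b},\qquad \av{G_b}=0,
\end{equation}
where $R_b$ is the part of degree $b$ of $e^{\ad_{G_{b-1}}}\cdots e^{\ad_{G_3}}H$. Thus $R_3=V_3$, and $R_b-V_b$ depends only on $V_3,\dots,V_{b-1}$. The canonical form is
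\begin{equation}\label{bnf}
B_V=UH=H_2+\sum_{b\ge3}\av{R_b},\qquad U=\cdots e^{\ad_{G_4}}e^{\ad_{G_3}} .
\end{equation}
Its coefficients are polynomials in the $v_\alpha$ over $\QQ(\omega)$. Since $\Sigma$ acts on phase space as a subgroup of the torus, $B_{V\circ\sigma}=B_V$.

Next we recall how the $\nu_k$ are computed. For a smooth potential, the equation $\partial_tE=-H*E$, $E|_{t=0}=1$, has the formal solution
\begin{equation}\label{E}
E=e^{-tH}\sum_k\hb^{2k}q_k(t,x,\xi),
\end{equation}
where $q_0=1$ and $q_k$ is a universal polynomial in $t$, $\xi$ and the derivatives of $V$. The semi-classical functional calculus gives
\begin{equation}\label{nuk}
\nu_k(f)=\int \bigl(q_k(-\partial_s,x,\xi)f(s)\bigr)\big|_{s=H(x,\xi)}\,dx\,d\xi .
\end{equation}
(See \cite[Chapters 8--9]{DiS}, or \cite[\S2]{GW} for the same formula in terms of Kohn--Nirenberg symbols.)

The next proposition is a variant of results in \cite{GPU}, \cite{Col09} and \cite{CoG}. We include a proof because we need to start from the $\nu_k$ alone, with no assumption on the minima of $\tV$.

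\begin{proposition}\label{toB}
Suppose that $V$ has a unique global minimum, which is non-degenerate, with frequencies $\omega_j$ linearly independent over $\QQ$. Let $\tV$ have the same invariants below some $a>\min V$. Then $\min\tV=\min V$, this value is attained at a single non-degenerate point with the same frequencies, and in the coordinates \eqref{taylor} we have $B_{\tV}=B_V$.
\end{proposition}

\begin{proof}
The invariant $\nu_0$ determines $\Vol\{H<s\}$ for $s<a$. So the two minimum values agree, and we take them to be $0$. Moreover $\Vol\{\widetilde H<s\}=O(s^n)$ as $s\to0$. Near a degenerate minimum we would have $\tV\le\varepsilon x_1^2+C(x_2^2+\dots+x_n^2)$ for every $\varepsilon>0$, which contradicts this bound. Hence the global minima of $\tV$ are non-degenerate, and finite in number.

For the moment let the frequencies be arbitrary, and let $K\in\cA$ be $H_2$ plus terms of degree $\ge3$. Put $E_K=\sum_l(-t)^lK^{*l}/l!$. Give $t$ degree $-2$, and let $E_K^{(j)}$, $j\ge0$, be the part of $E_K$ of degree $j$. Writing $E_K$ in the form \eqref{E} and expanding the exponential about $e^{-tH_2}$, we see that the coefficient of $\hb^{2k}$ in $E_K^{(j)}$ is $e^{-tH_2}$ times a polynomial in $(t,x,\xi)$. So we may define, coefficient by coefficient,
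\[
Z_K^{(j)}=\int E_K^{(j)}\,dx\,d\xi .
\]
The coefficient of $\hb^{2k}$ in $Z_K^{(j)}$ is a multiple of $t^{2k-n-j/2}$. Now take $f(s)=\chi(s)e^{-ts}$ in \eqref{nuk}, with a cutoff $\chi$ equal to $1$ near $0$, and let $t\to\infty$. By Laplace's method, the invariants determine for each $j$ the sum of $Z_H^{(j)}$ over the global minima.

With $\beta=\hb t$, Mehler's formula reads
\[
E_{H_2}=\prod_j\frac1{\cosh(\beta\omega_j/2)}
\exp\Bigl(-\frac{2I_j}{\hb\omega_j}\tanh\frac{\beta\omega_j}2\Bigr),
\]
and therefore
\begin{equation}\label{mehler}
\int I^\alpha E_{H_2}\,dx\,d\xi=(2\pi\hb)^n\,\alpha!\prod_j
\frac{\bigl(\tfrac12\hb\omega_j\coth(\beta\omega_j/2)\bigr)^{\alpha_j}}{2\sinh(\beta\omega_j/2)} .
\end{equation}
Here we identify a meromorphic function of $\beta$ with its Laurent series at $0$. Since $E_K^{(0)}=E_{H_2}$, we find that $(2\pi\hb)^{-n}Z_K^{(0)}$ is the sum of $e^{-\beta e}$ over the numbers $e=\sum(m_j+\frac12)\omega_j$, $m_j\in\{0,1,2,\dots\}$. So the list of these numbers for $V$ is the union, with multiplicities, of the lists for the minima of $\tV$. Consider the minimum of $\tV$ which contributes the smallest number. Its frequencies satisfy $\sum\widetilde\omega_j=\sum\omega_j$, and each $\widetilde\omega_j$ is a non-zero combination of the $\omega_i$ with non-negative integer coefficients. By linear independence, $\widetilde\omega$ is a permutation of $\omega$. This minimum then accounts for the whole list, and there is no other.

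We now have $Z^{(j)}_{\widetilde H}=Z^{(j)}_H$ for all $j$. Each term $\tau^j(\cdots)$ of \eqref{ad} is a divergence, and $E_{UH}=UE_H$ because $U$ is an automorphism for $*$. Hence $Z^{(j)}_H=Z^{(j)}_{B_V}$, and likewise for $\tV$. Suppose that $B_{\tV}\ne B_V$, and let $\delta=\sum c_{\alpha,l}I^\alpha\hb^{2l}$ be the lowest non-zero homogeneous part of the difference. Since $\delta$ commutes with $H_2$, the lowest part of $E_{B_{\tV}}-E_{B_V}$ is $-t\,\delta*E_{H_2}$. Its integral is $-t\int\delta\,E_{H_2}$, and this must vanish. By \eqref{mehler}, and because $l$ is determined by $|\alpha|$, we obtain a non-trivial polynomial relation among the functions $\coth(\beta\omega_j/2)$. This is impossible, since the functions $e^{\beta\omega_j}$ are algebraically independent.
\end{proof}

\section{The First Variation of the Canonical Form}

In this section $V$ and $\tV$ are formal series \eqref{taylor} with the same frequencies, linearly independent over $\QQ$. Objects attached to $\tV$ carry a tilde. We will vary a series by applying a derivation of the field $\CC$ to its coefficients. The advantage is that the equation $B_V=B_{\tV}$ can then be differentiated, although $\tV$ is not known to depend smoothly on $V$.

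\begin{lemma}\label{variation}
If $D$ is a derivation of the field $\CC$ vanishing on $\QQ(\omega)$, then $DB_V=\av{U(DV)}$.
\end{lemma}

\begin{proof}
The coefficients in \eqref{ad} are rational, so $[D,\ad_G]=\ad_{DG}$. Consequently
\[
e^{\ad_G}De^{-\ad_G}=D-\ad_{G'},\qquad G'=\sum_{l\ge0}\frac{\ad_G^l(DG)}{(l+1)!}.
\]
Applying this to $G_3,G_4,\dots$ in turn, we get $UDU^{-1}=D-\ad_K$ for some $K\in\cA$. The process converges because the step involving $G_b$ changes $K$ only in degrees $\ge b$. Since $DH=DV$, it follows that $U(DV)=DB_V-\ad_KB_V$. Now take averages. The series $B_V$ and $DB_V$ are torus invariant, and $\av{\ad_KB_V}=\ad_{\av K}B_V=0$.
\end{proof}

It is easier to work with the transpose of the map $f\mapsto\av{Uf}$. We introduce a second grading, the \emph{weight}, in which $x_j$ and $\xi_j$ have weight $1$ and $\tau$ has weight $3$. (The same count appears in \cite{Wei}, where it bounds the jet on which a coefficient of $B_V$ depends.) Averaging preserves weight.

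Consider a monomial of $G_b$ containing $\tau^i$, and the term of index $j$ in \eqref{ad}. This term vanishes unless $2j+1\le b-4i$. It raises the degree by $b-2$ and the power of $\tau$ by $i+j$, so it raises the weight by $b-2-i-j$. This gives the following rule:
\begin{equation}\label{rule}
\begin{gathered}
\text{$\ad_{G_{2r+2}}$ and $\ad_{G_{2r+3}}$ raise weight by at least $r$, with equality}\\
\text{only for $(i,j)=(0,r)$ and $(i,j)=(0,r+1)$ respectively.}
\end{gathered}
\end{equation}
Hence $U=U_0+U_1+\cdots$, where $U_r$ raises weight by exactly $r$. The operator $U_0$ is the exponential of the term $j=1$ of $\ad_{G_3}$, which has constant coefficients. In particular
\begin{equation}\label{U0}
U_0\,e^{\eta\cdot x}=e^{\eta\cdot x+\tau P(\eta)},\qquad P(\eta)=G_3(0,\eta).
\end{equation}

Let $\cF=\CC[\theta_1,\dots,\theta_n,u]$, where $\theta_j$ has weight $2$ and $u$ has weight $3$. By the description of $\av{x^\alpha}$ in \S2, each $F\in\cF$ defines a unique linear functional $\ell_F$ on $\CC[[I,\tau]]$ such that
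\[
\ell_F\av g=\bigl(F(\partial_{x_1}^2,\dots,\partial_{x_n}^2,\partial_\tau)g\bigr)(0)
\qquad\text{for all }g\in\CC[[x,\tau]].
\]
Define
\begin{equation}\label{T}
(TF)(\eta)=\ell_F\av{Ue^{\eta\cdot x}} .
\end{equation}
If $F$ is homogeneous of weight $w$, then $\ell_F$ involves only terms of weight $w$, so $U_r$ contributes to $TF$ a homogeneous polynomial of degree $w-r$. Thus $T$ maps $\cF$ to $\CC[\eta]$, and
\begin{equation}\label{transpose}
\ell_F\av{Uf}=\bigl((TF)(\partial_x)f\bigr)(0)\qquad\text{for all } f\in\CC[[x]].
\end{equation}
Let $L:\cF\to\CC[\eta]$ be the ring homomorphism
\[
(LF)(\eta)=F(\eta_1^2,\dots,\eta_n^2,P(\eta)).
\]
From the definition of $\ell_F$ we have
\begin{equation}\label{ell}
\ell_F\av{\tau^le^{\eta\cdot x+\tau P(\eta)}}=(L\partial_u^lF)(\eta).
\end{equation}
By \eqref{U0} and the case $l=0$, the leading part of $T$ is $L$.

Now let $r\ge1$, and suppose that $\tV_b=V_b$ for $b\le2r+1$. Write $\Gamma_b=\widetilde G_b-G_b$, so that $\Gamma_b=0$ for $b\le2r+1$. The product of the common factors of $U$ and $\widetilde U$ is $U_0$ plus terms which raise weight. By \eqref{rule}, and since $2r>r$, the product of the remaining factors of $U$ is $1+\ad_{G_{2r+2}}+\ad_{G_{2r+3}}$ plus terms which raise weight by more than $r$. Modulo terms of the latter kind, therefore,
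\[
\widetilde U-U\equiv(\ad_{\Gamma_{2r+2}}+\ad_{\Gamma_{2r+3}})\,U_0 .
\]
By \eqref{homol}, $\{H_2,\Gamma_{2r+2}\}=W-\av W$ with $W=\tV_{2r+2}-V_{2r+2}$. So $\Gamma_{2r+2}$ is independent of $\tau$ and odd in $\xi$, and its part of degree $\ge 2r+1$ in $\xi$ is $x\cdot X(\xi)$, where we set
\begin{equation}\label{XY}
X(\eta)=(\nabla_x\Gamma_{2r+2})(0,\eta),\qquad Y(\eta)=\Gamma_{2r+3}(0,\eta)|_{\tau=0}.
\end{equation}
By \eqref{ad} and \eqref{rule}, the part of $\widetilde U-U$ which raises weight by exactly $r$ sends $e^{\eta\cdot x}$ to
\[
\bigl(\tau^r\,x\cdot X+\tau^{r+1}Y\bigr)e^{\eta\cdot x+\tau P}
=\bigl(\tau^r\,X\cdot\nabla_\eta+\tau^{r+1}(Y-X\cdot\nabla P)\bigr)e^{\eta\cdot x+\tau P}.
\]
Combining this with \eqref{ell}, we arrive at the following statement.

\begin{proposition}\label{leading}
Let $F\in\cF$ be homogeneous of weight $w$. Then $TF-LF$ has degree less than $w$. If $r\ge1$ and $\tV_b=V_b$ for $b\le2r+1$, then $(\widetilde T-T)F$ has degree at most $w-r$, and its part of degree $w-r$ is
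\begin{equation}\label{M}
MF=X\cdot\nabla(L\partial_u^rF)+(Y-X\cdot\nabla P)\,L\partial_u^{r+1}F .
\end{equation}
\end{proposition}

\section{Inverse Spectral Result: Recovering the Taylor Series}

Assume now that $V$ is in general position, and that $\tV$ is any complex series \eqref{taylor} with the same frequencies and with $B_{\tV}=B_V$. Let $\cF_w\subset\cF$ be the space of polynomials of weight $\le w$, and let $N_w=\binom{w+n}n\sim w^n/n!$ be the dimension of the space of polynomials in $\eta$ of degree $\le w$. For any fixed $c$, the polynomials $\varphi(\theta)$ of weight $\le w-c$ form a space of dimension
\begin{equation}\label{count}
(2^{-n}+o(1))\,N_w\qquad (w\to\infty).
\end{equation}

By Lemma \ref{app}(i), $P$ is obtained from $V_3$ by multiplying each coefficient by a non-zero number depending only on $\omega$. So by (b) the $2^n$ polynomials $P\circ\sigma$ are distinct. The product $\prod_{\sigma\in\Sigma}(u-P(\sigma\eta))$ is even in each $\eta_j$, so it equals $\Pi(\eta_1^2,\dots,\eta_n^2,u)$ for some $\Pi\in\cF$. We have
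\begin{equation}\label{Pi}
L\Pi=0,\qquad Q:=L\partial_u\Pi=\prod_{\sigma\ne1}(P-P\circ\sigma)\ne0 .
\end{equation}
Condition (c) enters only through the next lemma.

\begin{lemma}\label{small}
Let $r\ge0$ and let $M:\cF\to\CC[\eta]$ be linear. Suppose that for every $F$ homogeneous of weight $w$, the polynomial $(\widetilde T-T)F$ has degree at most $w-r$, and its part of degree $w-r$ is $MF$. Then the rank of $M$ on $\cF_w\cap\ker L$ is $o(w^n)$.
\end{lemma}

\begin{proof}
Extend the family $(v_\alpha)_{|\alpha|\ge m}$ to a transcendence basis of $\CC$ over $\QQ(\omega)$. In characteristic zero, derivations extend to algebraic extensions. So each $\partial/\partial v_\alpha$, $|\alpha|\ge m$, extends to a derivation $D_\alpha$ of $\CC$ vanishing on $\QQ(\omega)$, and $D_\alpha V$ is $x^\alpha$ plus a polynomial of degree less than $m$. Apply $D_\alpha$ to the equation $B_V=B_{\tV}$. By Lemma \ref{variation} and \eqref{transpose},
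\[
\bigl((TF)(\partial_x)D_\alpha V\bigr)(0)=\bigl((\widetilde TF)(\partial_x)D_\alpha\tV\bigr)(0)
\qquad\text{for all }F\in\cF .
\]
For $F\in\cF_w$ the pair $(TF,\widetilde TF)$ lies in a space of dimension $2N_w$. The equations above with $m\le|\alpha|\le w$ are $N_w-N_{m-1}$ linear conditions on this space, and they are independent because the $D_\alpha V$ are. So on $\cF_w$ we have
\[
\rank(T,\widetilde T-T)=\rank(T,\widetilde T)\le N_w+N_{m-1}.
\]
If $F$ is killed by $T$ and $\widetilde T-T$, then its part of highest weight is killed by $L$ and $M$. A subspace of $\cF_w$ has the same dimension as the span of the highest parts of its elements. Hence, on $\cF_w$,
\begin{equation}\label{upper}
\rank L+\rank(M|_{\ker L})=\rank(L,M)\le N_w+N_{m-1}.
\end{equation}

On the other hand, if $LF=0$, then $F(\eta_1^2,\dots,\eta_n^2,u)$, as a polynomial in $u$, has the $2^n$ distinct roots $P\circ\sigma$. So $L$ is injective on polynomials of degree less than $2^n$ in $u$. By \eqref{count} its rank on $\cF_w$ is at least $(1-o(1))N_w$, and the lemma follows from \eqref{upper}.
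\end{proof}

We first recover the cubic term. By Proposition \ref{leading}, the lemma applies with $r=0$ and $M=\widetilde L-L$. The polynomials $\Pi\,\varphi(\theta)$ lie in $\ker L$, and
\[
M(\Pi\varphi)=(\widetilde L\Pi)\,\varphi(\eta_1^2,\dots,\eta_n^2).
\]
If $\widetilde L\Pi$ were non-zero, \eqref{count} would contradict the lemma. Thus
\[
0=\widetilde L\Pi=\prod_{\sigma}(\widetilde P-P\circ\sigma),
\]
so $\widetilde P=P\circ\sigma$ for some $\sigma$, and $\tV_3=V_3\circ\sigma$ by Lemma \ref{app}(i). Replacing $\tV$ by $\tV\circ\sigma$, we may assume that $\tV_3=V_3$.

We now recover the remaining terms, two at a time. Suppose that $r\ge1$ and $\tV_b=V_b$ for $b\le2r+1$. The lemma applies to the operator \eqref{M}. By \eqref{Pi}, the polynomial $F=\Pi^{r+1}\varphi(\theta)$ lies in $\ker L$ and satisfies $L\partial_u^rF=0$, so that
\[
M(\Pi^{r+1}\varphi)=(r+1)!\,(Y-X\cdot\nabla P)\,Q^{r+1}\varphi(\eta_1^2,\dots,\eta_n^2).
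\]
As before, this forces $Y=X\cdot\nabla P$. The polynomials $\Pi^r\varphi(\theta)$ also lie in $\ker L$, and now
\begin{equation}\label{second}
M(\Pi^r\varphi)=r!\,X\cdot\nabla\bigl(Q^r\varphi(\eta_1^2,\dots,\eta_n^2)\bigr).
\end{equation}
Suppose that some component $X_i$ is non-zero, and choose a hyperplane $\eta_i=c$ on which it does not vanish identically. A non-zero polynomial $p$ with $X\cdot\nabla p=0$ cannot vanish on this hyperplane. Indeed, if $p=(\eta_i-c)^lp_1$ with $l\ge1$ maximal, then $X_ip_1$ would vanish there, which it does not. So the kernel of $X\cdot\nabla$ on polynomials of degree $\le w$ has dimension $O(w^{n-1})$, and \eqref{second} and \eqref{count} again contradict the lemma. We have shown that $X=0$ and $Y=0$.

Let $W=\tV_{2r+2}-V_{2r+2}$. Since the canonical forms agree, \eqref{bnf} gives $\av W=0$, and so $\{H_2,\Gamma_{2r+2}\}=W$. As $X=0$, Lemma \ref{app}(ii) gives $W=0$. It then follows from \eqref{homol} that $\{H_2,\Gamma_{2r+3}\}=\tV_{2r+3}-V_{2r+3}$. As $Y=0$, Lemma \ref{app}(i) gives $\tV_{2r+3}=V_{2r+3}$. This completes the induction, and proves

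\begin{proposition}\label{formal}
If $V$ is in general position, and $\tV$ is a complex series \eqref{taylor} with the same frequencies and the same canonical form, then $\tV=V\circ\sigma$ for some $\sigma\in\Sigma$.
\end{proposition}

Together with Proposition \ref{toB} this yields our local result.

\begin{theorem}\label{local}
Suppose that $V$ has a unique global minimum, which is non-degenerate, and that its Taylor series there is in general position. Let $\tV$ be any smooth potential with the same invariants as $V$ below some $a>\min V$. Then there is an isometry $g$ such that $\tV-V\circ g$ vanishes to infinite order at the minimum of $V\circ g$. If both potentials are real analytic, then $\tV=V\circ g$.
\end{theorem}

\begin{remark}
To recover a finite jet, one can replace (b) and (c) by an open dense condition. Fix $\omega$ satisfying (a), and let $p$ be a $\Sigma$-invariant polynomial in the $v_\alpha$ with rational coefficients. Take $V$ with all the $v_\alpha$ algebraically independent over $\QQ(\omega)$, and let $\mathbb K$ be the field generated by $\omega$ and the coefficients of $B_V$. By Proposition \ref{formal}, every automorphism of $\CC$ over $\mathbb K$ sends $V$ to some $V\circ\sigma$, and so fixes $p(V)$. Hence $p(V)\in\mathbb K$, that is,
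\[
p_1(B_V)\,p(V)=p_2(B_V),\qquad p_1(B_V)\ne0,
\]
where $p_1,p_2$ are polynomials over $\QQ(\omega)$ in finitely many coefficients of $B_V$. By algebraic independence the equation is an identity in the $v_\alpha$. Finitely many such $p$ separate the $\Sigma$-orbits of $N$-jets. So for each $N$, finitely many coefficients of $B_V$ determine the $N$-jet of $V$ up to $\Sigma$, by rational formulas, provided a certain finite jet of $V$ avoids a proper algebraic subset.
\end{remark}

\section{Spectral Invariants for Confining Potentials}

It is well known that heat invariants can be used to bound the Sobolev norms of a potential; see \cite{Bru}. In the semi-classical setting we have two parameters, $t$ and $\hb$, and this will let us isolate the norms exactly.

Let $V\in\cP^d$ and $t>0$. Take $f(s)=\chi(s/R)e^{-ts}$ in \eqref{nuk}, with $\chi\in C_0^\infty(\RR)$ equal to $1$ near $0$, and let $R\to\infty$. By dominated convergence, the invariants determine $\int q_ke^{-tH}dx\,d\xi$. The integral in $\xi$ is given by the Wigner--Kirkwood expansion, which we use in the following form. Let $(\gamma_s)_{0\le s\le1}$ be the standard Brownian bridge in $\RR^n$, and let $\phi_k(t,x)$ be the coefficient of $\varepsilon^{2k}$ in the formal Taylor expansion of
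\begin{equation}\label{FK}
\mathbb E\exp\Bigl(-t\int_0^1V(x+\varepsilon\gamma_s)\,ds\Bigr).
\end{equation}
Then
\begin{equation}\label{WK}
\int q_ke^{-tH}\,d\xi=(2\pi/t)^{n/2}\,t^k\,\phi_k(t,x).
\end{equation}
Indeed, both sides depend only on a finite jet of $V$ at $x$, so it is enough to consider $V\in C_0^\infty$. In that case both sides are the coefficient of $\hb^{2k}$ in $(2\pi\hb)^ne^{-tS_\hb}(x,x)$. For the left side this is \eqref{E}. For the right side it is the Feynman--Kac formula \cite{Sim}, by which $e^{-tS_\hb}(x,x)$ is $(2\pi\hb^2t)^{-n/2}$ times \eqref{FK} with $\varepsilon=\hb\sqrt t$.

So the function $A_k(t)=\int\phi_k(t,x)\,dx$ is determined by the invariants. Now $\phi_k$ is a linear combination of terms
\[
t^le^{-tV}\,\partial^{\alpha^1}V\cdots\partial^{\alpha^l}V,\qquad|\alpha^1|+\dots+|\alpha^l|=2k .
\]
By \eqref{class}, $(t(1+|x|)^d)^ie^{-tV}$ is bounded on $[0,1]\times\RR^n$ for every $i\ge0$. Therefore
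\[
|\partial_t^j\phi_k(t,x)|\le C(1+|x|)^{jd-2k},\qquad 0\le t\le1,\quad j=0,1,2 .
\]
Assume that $k>d+n/2$. Then $A_k$ is of class $C^2$ on $[0,1]$, and by \eqref{FK}
\[
A_k''(0)=\int_0^1\!\!\int_0^1\mathbb E\int\sum_{i+j=2k}
\frac{(\gamma_s\cdot\nabla)^iV\;(\gamma_{s'}\cdot\nabla)^jV}{i!\,j!}\,dx\,ds\,ds'.
\]
We may integrate by parts in $x$, since the boundary terms on $|x|=R$ are $O(R^{n+2d-2k})$. This replaces the sum by $V\,((\gamma_{s'}-\gamma_s)\cdot\nabla)^{2k}V/(2k)!$. The components of $\gamma_{s'}-\gamma_s$ are independent centered Gaussians of variance $\kappa=|s-s'|(1-|s-s'|)$. Hence
\[
A_k''(0)=c_k\int V\Delta^kV\,dx=(-1)^kc_k\|\nabla^kV\|^2,\qquad
c_k=\frac1{2^kk!}\int_0^1\!\!\int_0^1\kappa^k\,ds\,ds'>0,
\]
where $\|\nabla^kV\|^2=\sum_{i_1,\dots,i_k}\int(\partial_{i_1}\cdots\partial_{i_k}V)^2dx$. We have obtained

\begin{theorem}\label{sobolev}
If $V,\tV\in\cP^d$ have the same invariants, then $\|\nabla^k\tV\|=\|\nabla^kV\|$ for every integer $k>d+n/2$.
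\end{theorem}

\section{Inverse Spectral Result: Recovering a Generic Smooth Potential}

Let $\mathcal D$ be the set of $V\in\cP^d$ which satisfy the hypotheses of Theorem \ref{local} and whose Fourier transform has compact support. Such potentials are real analytic.

\begin{lemma}\label{dense}
$\mathcal D$ is dense in $\cP^d$.
\end{lemma}

\begin{proof}
Let $p$ be a global minimum point of $V\in\cP^d$. After subtracting $\varepsilon e^{-|x-p|^2}$ we may assume that the global minimum is unique and non-degenerate. This is an open condition in $\cP^d$.

Fix a real Schwartz function $\psi$ with $\widehat\psi\in C_0^\infty$, $\int\psi=1$ and $\psi(0)\ne0$. For $0<\varepsilon\le1$, the mean value theorem and \eqref{class} give
\[
|\partial^\alpha V(x-\varepsilon y)-\partial^\alpha V(x)|\le C\varepsilon(1+|y|)^{C}(1+|x|)^{d-|\alpha|},
\]
with $C$ depending on $\alpha$. So the convolution of $V$ with $\varepsilon^{-n}\psi(\cdot/\varepsilon)$ tends to $V$ in $\cP^d$, and we may also assume that $\widehat V$ has compact support.

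Finally, choose coordinates as in \eqref{taylor} and add to $V$ the function $\sum\varepsilon_\alpha x^\alpha\psi(x)$, where $x^\alpha$ runs over the squares $x_j^2$ and the monomials of degree $\ge3$. The term with index $\alpha$ changes the coefficient of $x^\alpha$ by $\varepsilon_\alpha\psi(0)$, and otherwise affects only coefficients of higher degree. Choose the $\varepsilon_\alpha$ in order of degree, so that each new coefficient is transcendental over the field generated by the earlier ones. Only countably many values are excluded at each step. We can therefore make the series converge in the Schwartz space, to an arbitrarily small sum. The Fourier transform of the sum is supported in the support of $\widehat\psi$, and the origin remains the unique global minimum. Conditions (a) and (c) hold by construction, and (b) holds because the coefficient of each $x_j^3$ is non-zero.
\end{proof}

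For a positive integer $R$, let $\mathcal K_R$ be the set of $\tV\in\cP^d$ such that
\begin{equation}\label{KR}
R^{-1}|x|^d-R\le\tV(x)\le R(1+|x|)^d\qquad\text{for all }x.
\end{equation}
These sets increase with $R$, and their union is $\cP^d$.

\begin{lemma}\label{stable}
Let $V_j\to V$ in $\cP^d$, with $V\in\mathcal D$. Suppose that $\tV_j\in\mathcal K_R$ has the same invariants as $V_j$. Then a subsequence of $\tV_j$ converges, uniformly on compact sets, to $V\circ g$ for some isometry $g$.
\end{lemma}

\begin{proof}
Let $\widehat V$ be supported in the ball of radius $\rho\ge1$ about the origin. By Theorem \ref{sobolev} and Plancherel's theorem, for $k>d+n/2$,
\[
\|\nabla^k\tV_j\|=\|\nabla^kV_j\|\longrightarrow\|\nabla^kV\|\le C\rho^k,
\]
with $C$ independent of $k$. Together with \eqref{KR}, this bounds the $\tV_j$ in every Sobolev space on every ball. So a subsequence converges, with all derivatives and uniformly on compact sets, to a smooth function $\tV$ satisfying \eqref{KR}.

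For fixed $f$, the lower bound in \eqref{KR} confines the integrands in \eqref{nuk} for all the $\tV_j$ to one compact set. The same is true for the $V_j$. We may therefore pass to the limit, and $\tV$ has the same invariants as $V$. By Fatou's lemma $\|\nabla^k\tV\|\le C\rho^k$ for $k>d+n/2$, and the Sobolev inequality gives $\sup|\partial^\alpha\tV|\le C'\rho^{|\alpha|}$ for $|\alpha|>d+n/2$. Thus $\tV$ is real analytic, and $\tV=V\circ g$ by Theorem \ref{local}.
\end{proof}

Let $\mathcal E_R$ be the set of $V\in\cP^d$ for which some $\tV\in\mathcal K_R$ has the same invariants as $V$ and satisfies
\begin{equation}\label{far}
\sup_{|x|\le R}|\tV(x)-V(gx)|\ge1/R\qquad\text{for every isometry }g .
\end{equation}
The closure of $\mathcal E_R$ does not meet $\mathcal D$. To see this, suppose that $V_j\in\mathcal E_R$ and $V_j\to V\in\mathcal D$, and let $\tV_j$ be the corresponding elements of $\mathcal K_R$. By Lemma \ref{stable}, along a subsequence both $\tV_j$ and $V_j\circ g$ converge to $V\circ g$ uniformly on $|x|\le R$, in contradiction to \eqref{far}. By Lemma \ref{dense} and Baire's theorem,
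\[
\mathcal G=\cP^d\setminus\bigcup_{R\ge1}\overline{\mathcal E_R}
\]
is a dense $G_\delta$ set.

Now let $V\in\mathcal G$, and let $\tV\in\cP^{d'}$ have the same invariants. For large $s$ the volume of $\{H<s\}$ is comparable to $s^{n/2+n/d}$, so $d'=d$. For every large $R$ we then have $\tV\in\mathcal K_R$. Since $V\notin\mathcal E_R$, there is an isometry $g_R$ with $|\tV-V\circ g_R|<1/R$ on $|x|\le R$. In particular $V(g_R(0))$ is bounded, and hence so is $g_R(0)$. A subsequence of the $g_R$ therefore converges to an isometry $g$, and $\tV=V\circ g$. This proves the main theorem.

\begin{theorem}\label{global}
For every $n\ge1$ and $d>0$ there is a dense $G_\delta$ subset $\mathcal G$ of $\cP^d$ with the following property. If $V\in\mathcal G$, and $\tV\in\bigcup_{d'>0}\cP^{d'}$ has the same invariants as $V$, then $\tV=V\circ g$ for an isometry $g$ of $\RR^n$.
\end{theorem}

\begin{remark}\label{counter}
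An exceptional set is unavoidable in every dimension, as one sees by adapting the one-dimensional examples of \cite{Col08}, \cite{GW} and \cite{GH}. Let $\psi_1,\psi_2\in C_0^\infty(\RR^n)$ be supported in disjoint spherical shells about the origin, and put
\[
V^g=(1+|x|^2)^{d/2}+\psi_1+\psi_2\circ g,\qquad g\in O(n).
\]
The integrand in \eqref{nuk} is local and $O(n)$-equivariant, so all the $V^g$ have the same invariants. Take $\psi_1,\psi_2$ non-negative, non-zero, and supported in small balls centered on the positive $x_1$-axis. An isometry carrying $V^{\mathrm{id}}$ to $V^{-\mathrm{id}}$ would fix the minimum at the origin, preserve $\psi_1$, and carry $\psi_2$ to $\psi_2(-x)$. There is no such isometry.
\end{remark}

\appendix
\section{The Homological Equation along $x=0$}

We prove here the fact about equation \eqref{homol} which was used in \S4.

\begin{lemma}\label{app}
Assume that the $\omega_j$ are algebraically independent over $\QQ$. Let $W=\sum_{|\alpha|=b}w_\alpha x^\alpha$ satisfy $\av W=0$, and let $G(x,\xi)$ be the solution of $\{H_2,G\}=W$, $\av G=0$.
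\begin{enumerate}
\item[(i)] If $b$ is odd, then $G(0,\eta)=-\sum c_\alpha w_\alpha\eta^\alpha$, where the $c_\alpha$ depend only on $\omega$ and are non-zero.
\item[(ii)] If $b$ is even and $(\nabla_xG)(0,\eta)$ vanishes identically, then $W=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The condition $\av W=0$ says that every $\alpha$ with $w_\alpha\ne0$ has an odd entry. On trigonometric sums without constant term, define a linear functional $J$ by $J(\sin\kappa t)=1/\kappa$ and $J(\cos\kappa t)=0$ for $\kappa\ne0$. Then $J(\varphi')=-\varphi(0)$. The flow of $H_2$ is given by
\[
x_j(t)=x_j\cos\omega_jt+\xi_js_j(t),\qquad s_j(t)=\frac{\sin\omega_jt}{\omega_j}.
\]
Along it, $G$ is a trigonometric sum without constant term whose derivative is $W(x(t))$. Hence $G=-J(W(x(t)))$. In particular
\[
G(0,\eta)=-\sum_\alpha c_\alpha w_\alpha\eta^\alpha,\qquad
\eta_i\,\partial_{x_i}G(0,\eta)=-\sum_\alpha c_{\alpha,i}w_\alpha\eta^\alpha,
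\]
where
\[
c_\alpha=J\Bigl(\prod_js_j^{\alpha_j}\Bigr),\qquad
c_{\alpha,i}=J\Bigl((s_i^{\alpha_i})'\prod_{j\ne i}s_j^{\alpha_j}\Bigr).
\]
These are rational functions of $\omega$ with rational coefficients. Their denominators are products of the $\omega_j$ and of linear forms $\mu\cdot\omega$ with $\mu\equiv\alpha \pmod 2$. By algebraic independence, such a function is non-zero at $\omega$ unless it vanishes identically.

If $b$ is odd, no denominator vanishes at $(1,\dots,1)$, and at that point
\[
c_\alpha=J(\sin^bt)=\int_0^{\pi/2}\sin^bt\,dt>0,
\]
because $J(\sin lt)=\int_0^{\pi/2}\sin lt\,dt$ for odd $l$. This proves (i).

If $b$ is even and $\alpha$ has an odd entry $p=\alpha_i$, then $q=b-p$ is odd as well. Restrict to the line on which $\omega_i=y$ and $\omega_j=1$ for $j\ne i$. No denominator vanishes identically on it, since $\mu_i$ is odd. Write $\sin^pt=\sum a_l\sin lt$ and $\sin^qt=\sum a'_k\sin kt$, with $l\le p$ and $k\le q$ positive and odd. Then
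\[
c_{\alpha,i}=y^{-p}\sum_{l,k}a_l\,a'_k\,\frac{lky}{k^2-l^2y^2}.
\]
Only the term $l=1$, $k=q$ has a pole at $y=q$. Its coefficient is non-zero, since $a_1=\frac1\pi\int_0^{2\pi}\sin^{p+1}t\,dt>0$ and $a'_q=\pm2^{1-q}$. So $c_{\alpha,i}\ne0$, and (ii) follows.
\end{proof}

\end{document}
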